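# Schanuel's conjecture for the Carlitz exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Denis's analogue of Schanuel's conjecture for the Carlitz exponential, over every finite constant field. We also prove the corresponding Ax–Schanuel theorem. The proof adapts the auxiliary function of Anderson, Brownawell and Papanikolas to Frobenius difference equations with transcendental coefficients.

## 1. Introduction

Let $q$ be a power of a prime $p$. Put $A=\mathbb F_q[\theta]$ and $k=\mathbb F_q(\theta)$, with $|\theta|=q$. Let $\mathbb C_\infty$ be the completed algebraic closure of $\mathbb F_q((1/\theta))$. Throughout, $\exp$ denotes the Carlitz exponential
$$\exp z=\sum_{h\ge0}\frac{z^{q^h}}{D_h},\qquad D_0=1,\quad D_h=(\theta^{q^h}-\theta)D_{h-1}^q .$$
Its kernel is $A\tilde\pi$, where $\tilde\pi$ is the Carlitz period.

**Theorem A.** *If $u_1,\dots,u_n\in\mathbb C_\infty$ are linearly independent over $k$, then*
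$$\operatorname{trdeg}_k k(u_1,\dots,u_n,\exp u_1,\dots,\exp u_n)\ge n .$$

**Theorem B.** *Let $C\supset k$ be algebraically closed. Let $x_1,\dots,x_n\in C[[s_1,\dots,s_r]]$ have no constant term and be linearly independent over $k$. Let $d$ be the Krull dimension of the image of $C[[X_1,\dots,X_n]]$ under $X_i\mapsto x_i$. Then*
$$\operatorname{trdeg}_C C(x_1,\dots,x_n,\exp x_1,\dots,\exp x_n)\ge n+d .$$

Here $d$ is the dimension of the smallest formal subvariety containing $x$. It equals $r$ if the Jacobian of $x$ has rank $r$ at the origin.

### Previous results

Theorem A was conjectured by Denis [De]. See Pellarin [Pe, §2] for this formulation and its history. The main known cases were:

- $n=1$ (Wade [Wa]);
- all $u_i$ algebraic (Thiery [Th]);
- all $\exp u_i$ algebraic (Papanikolas [Pa], using the criterion of [ABP]; Estienne [Es] recently gave another proof);
- results on small transcendence degree, such as the analogue of Gelfond's theorem [BBT] and the algebraic independence of $\tilde\pi$ and $\exp1$ for $q\ge3$ [De].

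On the functional side, Kowalski's Ax–Schanuel theorems in characteristic $p$ do not cover the Carlitz exponential [Kow]. Binyamini, Novikov and Saettone proved Ax–Lindemann for products of two Drinfeld modules [BNS1] and Ax–Schanuel for the Drinfeld $j$-function [BNS2]. They name Ax–Schanuel for Drinfeld exponentials, already in the Carlitz case, as a next step.

To my knowledge, both Theorem A and Theorem B are new. The proofs use none of the results just listed. Drinfeld modules of higher rank, and Denis's stronger conjecture involving $\theta$-derivatives, are not treated here.

**Corollary.** *Each of the following families is algebraically independent over $k$.*

1. $\tilde\pi,\ \exp1,\ \exp\exp1,\ \exp\exp\exp1,\dots$
2. $u,\exp(\beta u),\dots,\exp(\beta^{d-1}u)$, *where $u\neq0$, $\exp u$ is algebraic, and $\beta$ is algebraic of degree $d$. This is the analogue of Gelfond's conjecture.*
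3. $u_1,\dots,u_m,\exp\beta_1,\dots,\exp\beta_n$, *where all $\exp u_i$ and $\beta_j$ are algebraic and each of the families $(u_i)$, $(\beta_j)$ is $k$-linearly independent.*

*Proof.* For (1), apply Theorem A inductively to initial segments of $\tilde\pi,1,\exp 1,\dots$. For (2), apply it to $u,\beta u,\dots,\beta^{d-1}u$. For (3), the case of a single number shows that the two $k$-spans meet only in $0$, so Theorem A applies to the union. ∎

### Method

The key idea of [ABP, §3.4] is that a Frobenius difference equation turns relations among values at $t=\theta$ into zeros of an auxiliary function at the points $\theta^{1/q^j}$. That argument ends with a Liouville inequality, so it needs algebraic coefficients.

We use a single point $\theta^{1/Q}$, with $Q=q^j$. It is purely inseparable of degree comparable to $Q$ over the complete field of coefficients, so one equation produces a zero of order comparable to $Q$. The auxiliary function then has degree polynomial in a parameter $\lambda$ but is doubly exponentially small. This margin lets us replace Liouville's inequality by the effective Nullstellensatz.

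The outcome is an approximate linear relation among the $u_i$ (§4). This proves Theorem A under a Diophantine hypothesis (§5), which suffices for Theorem B (§6). Theorem B then removes the hypothesis (§§7–8).

Other borrowed ideas are as follows. The use of the Nullstellensatz in algebraic independence is due to Brownawell. The functions $L_u$ below are those of [Pa], and go back to Anderson and Thakur. The reduction to additive polynomials in §3 is in the spirit of Mahler's method as used by Denis. Section 7 follows Zilber's deduction of a weak theorem on atypical intersections from Ax's theorem [Zi].

### Notation

The Carlitz module $a\mapsto\phi_a$ is the $\mathbb F_q$-linear action of $A$ with $\phi_\theta(z)=\theta z+z^q$. We have $\exp(az)=\phi_a(\exp z)$. In every complete valued extension of $\mathbb F_q((1/\theta))(\tilde\pi)$, the kernel of $\exp$ is $A\tilde\pi$, and $\exp$ is an isometric bijection of the open unit disc [Go, Ch. 3]. We write $\log$ for its inverse there, and for the inverse power series.

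Call $(\Lambda,F)$ *admissible* if $\Lambda\supset\mathbb F_q$ is an algebraically closed, trivially valued field and $F$ is a finite extension of $\Lambda((1/\theta))$ containing $\tilde\pi$. Then $F=\Lambda((\varpi))$ for a uniformizer $\varpi$. Put $k_\Lambda=\Lambda(\theta)$. We deduce Theorem A from the following statement.

**Theorem C.** *Let $(\Lambda,F)$ be admissible, and let $\tilde\pi,u_1,\dots,u_n\in F$ be linearly independent over $k$. Then*
$$\operatorname{trdeg}_{k_\Lambda}k_\Lambda(\tilde\pi,u_1,\dots,u_n,\exp u_1,\dots,\exp u_n)\ge n+1 .$$

## 2. Approximating varieties

Let $Y\subset\mathbb A^\ell_\Lambda$ be an irreducible closed subvariety of dimension $d$ and degree $\delta$. We use three standard facts, valid in every characteristic.

**(G1)** [He] $Y$ is the common zero set of polynomials of degree at most $\delta$. The closure of its image under a linear map has degree at most $\delta$. If $G$ does not vanish identically on $Y$, the degrees of the components of $Y\cap\{G=0\}$ sum to at most $\delta\deg G$.

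**(G2)** [Ch] The restrictions to $Y$ of polynomials of degree at most $N$ form a space of dimension at most $\delta\binom{N+d}{d}$.

**(G3)** [Ko] Suppose that $H$ vanishes at the common zeros of $G_1,\dots,G_r$, and that all these polynomials have degree at most $N$, with $N\ge3$. Then $H^M=\sum B_iG_i$, where $M$ and the degrees of the $B_i$ are at most $N^{c(\ell)}$.

Choose a non-principal ultrafilter on the positive integers $\lambda$. Objects may depend on $\lambda$ unless they are called *fixed*. Assertions about them are meant for *almost all* $\lambda$, that is, on a set in the ultrafilter. A quantity with finitely many possible values can thus be treated as fixed.

- A number $N$ is *moderate* if $N\le\lambda^c$ for some fixed $c$. A polynomial is *moderate* if its total degree is.
- An element $\varepsilon$ of a valued field is *negligible* if $|\varepsilon|\le q^{-q^{c\lambda}}$ for each fixed $c$. For vectors we use the maximum norm.

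If $\varepsilon$ is negligible and $N\ge 1$ is moderate, then anything of absolute value at most $q^N|\varepsilon|^{1/N}$ is negligible. A fixed element is negligible only if it is zero.

Let $\Omega$ be an algebraically closed non-archimedean valued field containing the trivially valued field $\Lambda$. Fix $z\in\Omega^\ell$.

**Lemma 2.1** (cf. [JKS]). *For $Y$ as above, there are $y\in Y(\Omega)$ and $G\in\Lambda[Z_1,\dots,Z_\ell]$, of degree at most $\delta$ and vanishing on $Y$, such that $|G(z)|\ge\min(1,|z-y|)^\delta$.*

*Proof.* Choose a linear map $\mathrm{pr}:\mathbb A^\ell\to\mathbb A^d$ over $\Lambda$ that is finite on $Y$. Let $S\subset Y(\Omega)$ be the fibre over $\mathrm{pr}(z)$. It is finite and nonempty.

For a nonzero vector $v\in\Omega^\ell$, the linear forms $f$ over $\Lambda$ with $|f(v)|<|v|$ make up a proper subspace. Since $\Lambda$ is infinite, some $f$ satisfies $|f(z-y)|=|z-y|$ for every $y\in S$.

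The image of $Y$ under $(\mathrm{pr},f)$ is a closed hypersurface. Its equation $G_0$ has degree at most $\delta$ and is monic in the last variable. Put $G=G_0(\mathrm{pr},f)$. Then $G(z)$ is a product of at most $\delta$ factors $f(z)-f(y)$ with $y\in S$. Take $y\in S$ closest to $z$. ∎

An *approximating variety* of $z$ is an irreducible $Y\subset\mathbb A_\Lambda^\ell$ of moderate degree, depending on $\lambda$, such that for every moderate $G\in\Lambda[Z]$,
$$G(z)\text{ is negligible}\iff G\text{ vanishes on }Y.$$

**Lemma 2.2.** *An approximating variety $Y$ exists and is unique. There is $y\in Y(\Omega)$ with $z-y$ negligible. The approximating variety of a subtuple of $z$ is the closure of the corresponding projection of $Y$.*

*Proof.* Consider irreducible varieties $Y$ of moderate degree having a point $y\in Y(\Omega)$ with $z-y$ negligible. The whole space is one. Choose one of least dimension. If a moderate $G$ vanishes on $Y$, then $G(z)=G(z)-G(y)$ is negligible.

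Conversely, suppose that $G$ is moderate, $G(z)$ is negligible, and $G$ does not vanish on $Y$. For each component $Y_j$ of $Y\cap\{G=0\}$ take $y_j,G_j$ from Lemma 2.1. Put $H=\prod G_j$, the empty product being $1$.

By (G1), $H$ is moderate. By (G1) and (G3), $H^M=BG+G'$, where $M,B,G'$ are moderate and $G'$ vanishes on $Y$. Hence $H(z)$ is negligible. So there is at least one component, and $z-y_j$ is negligible for the closest $y_j$. This contradicts minimality.

Uniqueness and the assertion on projections follow from (G1). ∎

The next lemma is a form of Gelfond's criterion.

**Lemma 2.3.** *Let $(\Lambda,F)$ be admissible and let $\alpha\in F$ be transcendental over $k_\Lambda$. For a suitable ultrafilter, the approximating variety of $(\theta,\alpha)$ is $\mathbb A^2$.*

*Proof.* It suffices to find infinitely many $\lambda$ for which every nonzero $G\in\Lambda[Z_1,Z_2]$ of degree at most $q^\lambda$ satisfies $|G(\theta,\alpha)|\ge q^{-q^{4\lambda}}$. We then take an ultrafilter containing this set.

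Otherwise, by factoring, we get for every large $\lambda$ an irreducible $H_\lambda$ of degree at most $q^\lambda$ with $|H_\lambda(\theta,\alpha)|\le q^{-q^{3\lambda}}$. It involves $Z_2$, since nonzero elements of $\Lambda[\theta]$ have absolute value at least $1$.

If $H_\lambda$ and $H_{\lambda+1}$ are not proportional, their resultant in $Z_2$ is a nonzero polynomial in $Z_1$. It has the form $UH_\lambda+VH_{\lambda+1}$ with $U,V$ of degree $O(q^{2\lambda})$. Evaluating gives $1\le q^{O(q^{2\lambda})-q^{3\lambda}}$, which is false for large $\lambda$. So the $H_\lambda$ are eventually proportional and vanish at $(\theta,\alpha)$, a contradiction. ∎

## 3. A lemma in difference algebra

For a series or rational function $f$ in $t$, let $f^{(j)}$ be obtained by raising its coefficients to the power $q^j$.

For a field $K\supset k$, define an $\mathbb F_q$-linear map $\epsilon:K[t]\to K$ by $\epsilon(\sum c_jt^j)=\sum\phi_{\theta^j}(c_j)$. For $\gamma\in K[t]$, $a\in A$ and $c\in K$, we have
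$$\epsilon\bigl(\gamma^{(1)}+(\theta-t)\gamma\bigr)=0,\qquad \epsilon\bigl(a(t)c\bigr)=\phi_a(c).\tag{3.1}$$

Let $\alpha_1,\dots,\alpha_m\in K$, and put $\alpha_0=0$ and $\mu=t-\theta^q$. Let $\tau$ be the endomorphism of $K(t)[X_0,\dots,X_m]$ given by $f\mapsto f^{(1)}$ on $K(t)$ and by $X_i\mapsto\mu(X_i-\alpha_i)$.

**Lemma 3.1.** *Let $P\in K[t,X_0,\dots,X_m]$ be irreducible, not in $K[t]$, and not a constant multiple of $X_0$. Suppose that $P$ divides $\tau P$. Then there are $a_1,\dots,a_m\in A$, not all zero, and $\gamma\in A[\alpha_1,\dots,\alpha_m][t]$, with $\deg a_i,\deg_t\gamma\le\deg_tP$, such that*
$$\gamma^{(1)}+(\theta-t)\gamma=\sum_{i=1}^m a_i(t)\alpha_i.\tag{3.2}$$
*In particular, $\sum\phi_{a_i}(\alpha_i)=0$.*

*Proof.* Say that $G\in K(t)[X]$ has *weight* $w$ if $\tau G=\mu^wG$. Suppose $G\ne0$ has weight $w$, and let $r$ be a nonzero coefficient of top degree in $X$. Then $r^{(1)}\mu^{\deg_XG}=\mu^wr$. Comparing degrees in $t$ gives
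$$w=\deg_XG,\qquad r^{(1)}=r,\qquad\text{so } r\in\mathbb F_q(t).\tag{3.3}$$
The coefficient of $X_0^l$ in $G$ has weight $w-l$. The Hasse derivative $\partial^IG$ with respect to $X$ has weight $w-|I|$, because $\partial^I\tau=\mu^{|I|}\tau\partial^I$.

Since $\tau$ preserves the degree in $X$, we have $\tau P=cP$ with $c\in K[t]$. Let $b\in K[t]$ be a nonzero coefficient of top degree in $P$. Then $b^{(1)}\mu^{\deg_XP}=cb$, so $P/b$ has weight $\deg_XP$. If $P$ involved only $X_0$, then (3.3), applied to the coefficients, would give $P=bX_0^{\deg_XP}$. This is excluded. Hence some coefficient $G_0$ of $P/b$, viewed as a polynomial in $X_0$, is nonconstant in $X_1,\dots,X_m$.

Choose $I$ with $|I|$ maximal such that $G=\partial^IG_0\notin K(t)$. Let $w\ge1$ be the weight of $G$. For $J\ne0$ we have $\partial^JG\in K(t)$, so by (3.3) it vanishes unless $|J|=w$. By Taylor's formula, $G-G(0)$ is additive and homogeneous of degree $w$. Therefore $w$ is a power of $p$, and
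$$G=\sum_{i=1}^m r_iX_i^w+g,$$
where $g\in K(t)$ and the $r_i\in\mathbb F_q(t)$ are not all zero. The weight equation becomes
$$g^{(1)}=\mu^w\Bigl(g+\sum r_i\alpha_i^w\Bigr).\tag{3.4}$$

Multiply $G$ by the least common denominator of the $r_i$. Let $\beta$ be the monic denominator of the new $g$. By (3.4), $\beta^{(1)}$ divides $\beta$, so $\beta\in\mathbb F_q[t]$. Multiply by $\beta$ as well. The total multiplier divides $b$. So we may assume that (3.4) holds with polynomials $r_i\in\mathbb F_q[t]$ and $g\in K[t]$ of degree at most $\deg_tP$.

As $\mu^w\in K[t^w]$, equation (3.4) splits according to the exponents of $t$ modulo $w$. Take a class in which some $r_i$ is nonzero, divide by the corresponding power of $t$, and take $w$-th roots. We obtain
$$g_1^{(1)}=\mu\Bigl(g_1+\sum a_i(t)\alpha_i\Bigr),$$
with $g_1\in\overline K[t]$ and with $a_i\in A$ not all zero, of degree at most $\deg_tP$.

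Define $\gamma=\sum\gamma_jt^j\in\overline K[t]$ by $\gamma^{(1)}=g_1+\sum a_i(t)\alpha_i$. Then $\gamma^{(2)}=\mu\gamma^{(1)}+\sum a_i(t)\alpha_i^q$, and untwisting gives (3.2). Writing $a_i(t)=\sum a_{ij}t^j$, we have
$$\gamma_{j-1}=\gamma_j^q+\theta\gamma_j-\sum_ia_{ij}\alpha_i.$$
Descending induction gives the assertions on the degree and coefficients of $\gamma$. The last statement follows from (3.1). ∎

## 4. The auxiliary function

Let $(\Lambda,F)$ be admissible. Fix $z\in F^\ell$ with $z_1=\theta$ and $\tilde\pi\in R:=\Lambda[z]$. Let $Y$ be its approximating variety, and put $K=\Lambda(Y)$.

A fixed polynomial vanishes at $z$ exactly when it vanishes on $Y$. Since the ideal of $z$ is finitely generated, we obtain surjections $R\to\Lambda[Y]$, $v\mapsto\bar v$. Each fixed nonzero $v$ has $\bar v\ne0$ for almost all $\lambda$. By Lemma 2.2, $Y$ has a point whose first coordinate has absolute value $q$. Thus $\bar\theta\notin\Lambda$. We identify $\bar\theta$ with $\theta$, so that $k_\Lambda\subset K$.

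**Proposition 4.1.** *Fix $u_1,\dots,u_m\in R$, $m\ge0$, with $\alpha_i:=\exp u_i\in R$. Put $u_0=\tilde\pi$ and $\alpha_0=0$. Suppose that $\operatorname{trdeg}_{k_\Lambda}K\le m$. Then there are $a_0,\dots,a_m\in A$ of moderate degree, with $a_1,\dots,a_m$ not all zero, such that*

1. $\sum_{i=1}^m\phi_{a_i}(\bar\alpha_i)=0$ *in $K$;*
2. $\sum_{i=0}^ma_iu_i$ *is negligible, and hence $\sum_{i=0}^ma_i\bar u_i=0$ in $K$.*

For $m=0$ this says that the hypothesis cannot hold.

*Proof.* Let $\mathbb T_r$ be the ring of series $f=\sum f_lt^l\in F[[t]]$ with $|f_l|r^l\to0$. It has the multiplicative norm $\|f\|_r=\max|f_l|r^l$. Put $\mathbb T=\mathbb T_q$ and $\|\cdot\|=\|\cdot\|_q$. Note that $\|f^{(1)}\|\le\|f\|^q$. For $u\in F$ define
$$L_u(t)=\sum_{h\ge0}\frac{u^{q^h}}{D_h}\,\frac{\theta-t}{\theta^{q^h}-t}\in\mathbb T .$$
The recursion for $D_h$ gives
$$L_u-\exp u=-\sum_{h\ge1}\frac{(u^{q^{h-1}}/D_{h-1})^q}{\theta^{q^h}-t}.$$
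Hence
$$L_u(\theta)=u,\qquad L_u^{(1)}=(t-\theta^q)(L_u-\exp u).\tag{4.1}$$

Write $L_i=L_{u_i}$. Fix $U_i,V_i\in\Lambda[Z]$ with $U_i(z)=u_i$, $V_i(z)=\alpha_i$ and $V_0=0$. On $\Lambda[Z,t,X_0,\dots,X_m]$ define three ring homomorphisms:

- $\operatorname{ev}G=G(z,t,L_0,\dots,L_m)\in\mathbb T$;
- $\sigma G=G(Z,Z_1,U_0,\dots,U_m)\in\Lambda[Z]$;
- $\tau$ is the $q$-th power map on $\Lambda[Z]$, fixes $t$, and sends $X_i$ to $(t-Z_1^q)(X_i-V_i)$.

By (4.1),
$$\operatorname{ev}(\tau G)=(\operatorname{ev}G)^{(1)},\qquad(\operatorname{ev}G)(\theta)=(\sigma G)(z).\tag{4.2}$$
Below, $c$ denotes various fixed positive constants.

**Step 1: construction.** Put $d=\dim Y\le m+1$ and $\delta=\deg Y$. Write $\theta=\eta^{p^e}$ with $\eta\in F\setminus F^p$. Set $\nu=\lambda^2$. Let $Q=q^j$ be the least power of $q$ with $Q\ge\delta\nu^{m+2}$, and put
$$Q'=Q/p^e,\qquad D=\Bigl\lfloor\frac{Q'}{4(m+1)\nu}\Bigr\rfloor .$$
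These numbers are moderate, and $D\ge Q/(c\nu)$.

Choose $d$ coordinates that are algebraically independent on $Y$. Let $\mathcal P$ be the $\Lambda$-space of polynomials in these coordinates, $t$ and $X_0,\dots,X_m$, of degree at most $Q'/2$ in $t$ and less than $D$ in each other variable. Then $\dim\mathcal P\ge D^{d+m+1}Q'/2$. No nonzero element of $\mathcal P$ vanishes on $Y\times\mathbb A^{m+2}$.

The recursion
$$\tau^{h}X_i=(t-Z_1^{q^h})\bigl(\tau^{h-1}X_i-V_i^{q^{h-1}}\bigr)$$
shows that $\deg\tau^jX_i\le cQ$. Since $\tau$ fixes $t$, we get $\deg\sigma\tau^jP\le cDQ$ for $P\in\mathcal P$.

The map $P\mapsto(\sigma\tau^jP)|_Y$ is semilinear for an automorphism of $\Lambda$. By (G2), its image has dimension at most $\delta(cDQ)^d$. Now
$$\frac{\dim\mathcal P}{\delta(cDQ)^d}\ge\frac{Q^{m+2-d}}{c\,\delta\,\nu^{m+1}}\ge\frac{\nu}{c}>1 .$$
Choose a nonzero $P$ in the kernel, and put $E=\operatorname{ev}P$. By (4.2),
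$$E(\theta^{1/Q})^Q=E^{(j)}(\theta)=(\sigma\tau^jP)(z).$$
The polynomial $\sigma\tau^jP$ is moderate and vanishes on $Y$. So $E(\theta^{1/Q})$ is negligible.

**Step 2: $E$ is negligible in $\mathbb T$.** Put
$$r=q^{q^\nu},\qquad \Pi=\prod_{h=1}^{\nu}\bigl(1-t/\theta^{q^h}\bigr),\qquad \tilde E=\Pi^{(m+1)D}E .$$
We have $\|\Pi\|=1$ and $\|\Pi\|_r\le r^\nu$. The polynomial $\Pi$ cancels the poles of $L_i$ in $|t|\le r$, and $\|\theta-t\|_r\le\|\theta^{q^h}-t\|_r$ for all $h$. Hence $\Pi L_i\in\mathbb T_r$ and $\|\Pi L_i\|_r\le cr^\nu$. It follows that
$$\|\tilde E\|=\|E\|,\qquad\|\tilde E\|_r\le c^{Q}\,r^{Q'/2+(m+1)D\nu}\le c^Qr^{3Q'/4}.$$

Weierstrass division over $F$ gives
$$\tilde E=(t^{Q'}-\eta)S+W,\qquad W=\sum_{l<Q'}w_lt^l\in F[t],\qquad\|S\|_r\le r^{-Q'}\|\tilde E\|_r .$$
So $\|(t^{Q'}-\eta)S\|\le q^{Q'}c^Qr^{-Q'/4}$, and the first summand is negligible. Also $\theta^{1/Q}=\eta^{1/Q'}$, so $W(\eta^{1/Q'})=\tilde E(\theta^{1/Q})$ is negligible.

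The elements $1,\eta,\dots,\eta^{p-1}$ form a basis of $F$ over the complete field $F^p$. By equivalence of norms there is a fixed $c_0\in(0,1]$ such that
$$\Bigl|\sum_{l<p}v_l^p\eta^l\Bigr|\ge c_0\max|v_l|^p\qquad(v_l\in F).$$
Grouping indices modulo $p$ and using induction on $i$ gives
$$\Bigl|\sum_{l<p^i}v_l^{p^i}\eta^l\Bigr|\ge c_0^{\,p^i-1}\max|v_l|^{p^i}.$$
With $p^i=Q'$, this yields $|W(\eta^{1/Q'})|\ge c_0\max|w_l|$. Since $\|W\|\le q^{Q'}\max|w_l|$, the polynomial $W$ is negligible in $\mathbb T$. So is $E$.

**Step 3: an invariant hypersurface.** Apply §2 in an algebraic closure of the fraction field of $\mathbb T$. For $-1\le i\le m$, let $Y_i$ be the approximating variety of $(z,t,L_0,\dots,L_i)$.

Since $\|\sum G_l(z)t^l\|=\max|G_l(z)|q^l$, we have $Y_{-1}=Y\times\mathbb A^1$. Each $Y_i$ dominates $Y_{i-1}$. By Step 2, $P$ vanishes on $Y_m$. So there is a least $i\ge0$ with $Y_i\ne Y\times\mathbb A^{i+2}$.

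Suppose that a moderate $G$ vanishes on $Y_i$. Then $\tau G$ is moderate and $\operatorname{ev}(\tau G)$ is negligible, so $\tau G$ vanishes on $Y_i$. For almost all $\lambda$, this holds simultaneously for all $G\in I(Y_i)$ of degree at most $\deg Y_i$: otherwise, choose a counterexample for each $\lambda$. By (G1), these $G$ generate an ideal with radical $I(Y_i)$. Thus $\tau I(Y_i)\subset I(Y_i)$.

The ideal $I(Y_i)$ induces a nonzero prime ideal of $K[t,X_0,\dots,X_i]$. By minimality of $i$, this prime meets $K[t,X_0,\dots,X_{i-1}]$ only in $0$. It is therefore generated by one irreducible polynomial $P_0$ involving $X_i$, and $P_0$ divides $\tau P_0$.

The polynomial $P_0$ divides the nonzero image of one of the polynomials $G$ above, so $\deg_tP_0$ is moderate. It is not a constant multiple of $X_0$, because $L_0$ is fixed and nonzero. Lemma 3.1 now gives $a_1,\dots,a_m\in A$, not all zero, and $\gamma\in\Lambda[Y][t]$, with $\deg a_l$ and $\deg_t\gamma$ moderate, such that
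$$\gamma^{(1)}+(\theta-t)\gamma=\sum_l a_l(t)\bar\alpha_l.\tag{4.3}$$
This proves (1).

**Step 4: the linear relation.** Take $y\in Y(\overline F)$ with $z-y$ negligible. Evaluate (4.3) at $y$:
$$\gamma'^{(1)}+(\theta'-t)\gamma'=\sum a_l(t)\alpha_l' .$$
Here $\theta'-\theta$ and all $\alpha'_l-\alpha_l$ are negligible. Let $M$ be the largest absolute value of a coefficient of $\gamma'$. The equation gives $M^q\le\max(qM,\max|\alpha'_l|)$, so $M\le c$. Consequently
$$\Delta:=\gamma'^{(1)}+(\theta-t)\gamma'-\sum a_l(t)\alpha_l=(\theta-\theta')\gamma'+\sum a_l(t)(\alpha_l'-\alpha_l)$$
has moderate degree, and the largest of its coefficients $\Delta_h$ is negligible.

Applying (3.1) gives $\sum\phi_{a_l}(\alpha_l)+\sum\phi_{\theta^h}(\Delta_h)=0$. Equivalently,
$$\exp\Bigl(\sum_{l=1}^m a_lu_l+\sum_h\theta^h\log\Delta_h\Bigr)=0 .$$
The argument therefore equals $-a_0\tilde\pi$ for some $a_0\in A$. Its size shows that $\deg a_0$ is moderate. The second sum is negligible, which proves (2). ∎

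## 5. Two cases of Theorem C

**Proposition 5.1.** *Theorem C holds in each of the following cases.*

(a) *All $\exp u_i$ are algebraic over $k_\Lambda$. This includes $n=0$.*

(b) *There is $c$ such that*
$$|a_0\tilde\pi+a_1u_1+\dots+a_nu_n|\ge q^{-c(1+\max\deg a_i)}$$
*for all $a_0,\dots,a_n\in A$ with $a_1,\dots,a_n$ not all zero.*

*Proof.* Put $\alpha_i=\exp u_i$ and $z=(\theta,\tilde\pi,u,\alpha)$, and take any non-principal ultrafilter. Suppose that the conclusion of Theorem C fails. Since $\Lambda[Y]$ is a quotient of $R$, we have $\operatorname{trdeg}_{k_\Lambda}K\le n$. So Proposition 4.1 applies with $m=n$.

In case (b), its conclusion (2) contradicts the hypothesis.

In case (a), every nonzero ideal of $\Lambda[\theta,\alpha]$ contains a nonzero element of $\Lambda[\theta]$. So $R\to K$ is injective on this subring. Conclusion (1) gives $\sum\phi_{a_i}(\alpha_i)=0$ in $F$. Then $\sum_{i\ge1} a_iu_i\in A\tilde\pi$, a contradiction. ∎

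## 6. Proof of Theorem B

The next lemma is the reason for allowing arbitrary constant fields $\Lambda$. Write $F_0\langle X_1,\dots,X_n\rangle$ for the Tate algebra of the closed unit polydisc over $F_0$. It contains the series $\exp X_i$.

**Lemma 6.1.** *Let $(\Lambda_0,F_0)$ be admissible. Let $B$ be a quotient of $F_0\langle X_1,\dots,X_n\rangle$ that is a domain of dimension $d'$. Denote the images of $X_i$ and $\exp X_i$ by $x_i$ and $\exp x_i$. Then there are an admissible pair $(\Lambda,F)$ extending $(\Lambda_0,F_0)$ and an injective $F_0$-algebra map $\iota:B\to F$ such that, with $u_i=\iota(x_i)$,*
$$\operatorname{trdeg}_{k_{\Lambda_0}}k_{\Lambda_0}(x,\exp x)=d'+\operatorname{trdeg}_{k_\Lambda}k_\Lambda(u,\exp u).$$

*Proof.* By Noether normalization [BGR, §6.1.2], $B$ is finite over a Tate subalgebra $T=F_0\langle\zeta_1,\dots,\zeta_{d'}\rangle$. The standard proof uses only changes of variables $X_i\mapsto X_i+X_j^{c_i}$ [BGR, §5.2.4]. So we may take $\zeta_j\in\mathbb F_q[x_1,\dots,x_n]$.

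Write $F_0=\Lambda_0((\varpi))$, and let $\Lambda$ be an algebraic closure of $\Lambda_0(\zeta)$. Then $T=\Lambda_0[\zeta]((\varpi))$ embeds isometrically in $\Lambda((\varpi))$. Extend this to an embedding $\iota$ of $B$ in a finite extension $F$ of $\Lambda((\varpi))$.

The map $\iota$ is $T$-linear on a finite Banach $T$-module, so it is continuous. Hence $\iota(\exp x_i)=\exp u_i$. Finally, $k_\Lambda$ is algebraic over $k_{\Lambda_0}(\zeta)$, a subfield of $k_{\Lambda_0}(u)$ of transcendence degree $d'$ over $k_{\Lambda_0}$. ∎

*Proof of Theorem B.* Let $\Lambda_0\subset C$ be the algebraic closure of the field generated over $\mathbb F_q$ by a transcendence basis of $C/k$. Then $C$ is algebraic over $k_{\Lambda_0}$, so we may compute the transcendence degree over $k_{\Lambda_0}$.

Put $F_0=\Lambda_0((1/\theta))(\tilde\pi)$, and embed $C$ in $\overline{F_0}$ over $k_{\Lambda_0}$. Let $B$ be the image of $F_0\langle X\rangle$ in $\overline{F_0}[[s]]$ under $X_i\mapsto x_i$. It is a domain. Put $d'=\dim B$.

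*We claim that $d'\ge d$.* Let $\mathfrak J\subset C[[X]]$ and $\mathfrak J'\subset\overline{F_0}[[X]]$ be the kernels of substitution. Any $C$-linear form on $\overline{F_0}$, applied coefficientwise, sends $\mathfrak J'$ into $\mathfrak J$. Hence, modulo each power of $(X)$, the ideal $\mathfrak J'$ is the span of $\mathfrak J$. Comparing Hilbert–Samuel functions shows that $S=\overline{F_0}[[X]]/\mathfrak J'$ has dimension $d$. The ideal $\mathfrak n=(x_1,\dots,x_n)$ of $B$ is maximal and generates the maximal ideal of $S$. A system of parameters of $B_{\mathfrak n}$ has at most $d'$ elements, and it generates an ideal of $S$ primary to the maximal ideal. This proves the claim.

Take $u_1,\dots,u_n\in F$ from Lemma 6.1. We check hypothesis (b) of Proposition 5.1. Write $x_i=\sum_Jx_{i,J}s^J$. Choose a finite set $\mathcal J$ such that the vectors $(x_{i,J})_i$ with $J\in\mathcal J$ span all such vectors. On $F_0^{n+1}$, the seminorms
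$$\Bigl|b_0+\sum b_iu_i\Bigr|\qquad\text{and}\qquad\max\Bigl(|b_0|,\ \max_{J\in\mathcal J}\Bigl|\sum b_ix_{i,J}\Bigr|\Bigr)$$
have the same kernel, because $\iota$ is injective. As $F_0$ is complete, they are equivalent.

Let $a_1,\dots,a_n\in A$ be not all zero. Then $\sum a_ix_{i,J}\neq0$ for some $J\in\mathcal J$. This element lies in a fixed finite extension of $\Lambda_0(\theta)$, and its polar divisor has degree $O(1+\max\deg a_i)$. Its order of vanishing at any place obeys the same bound. Taking $b_0=a_0\tilde\pi$ and $b_i=a_i$ proves (b). In particular, $\tilde\pi,u_1,\dots,u_n$ are linearly independent.

Proposition 5.1 gives $\operatorname{trdeg}_{k_\Lambda}k_\Lambda(u,\exp u)\ge n$. Lemma 6.1 then gives the lower bound $n+d'\ge n+d$. ∎

## 7. A uniform consequence of Theorem B

Let $K\supset C\supset k$ be fields with $C$ algebraically closed. The quotient $K/C$ is a torsion-free $A$-module through $\phi$. For $\beta\in K^n$, put $\operatorname{td}(\beta)=\operatorname{trdeg}_CC(\beta)$, and let $\operatorname{rk}(\beta)$ be the rank of the submodule of $K/C$ generated by the $\beta_i$. The group $\mathrm{GL}_n(A)$ acts through $\phi$ by additive polynomial automorphisms, preserving both numbers.

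Now let such data $K_\lambda,C_\lambda,\beta_\lambda$ be given for each $\lambda$. Let $K^*\supset C^*$ be the ultraproducts, and let $\beta^*$ be the class of $(\beta_\lambda)$. The field $C^*$ is algebraically closed. Let $d$ and $\rho$ be the values of $\operatorname{td}(\beta_\lambda)$ and $\operatorname{rk}(\beta_\lambda)$ for almost all $\lambda$. Put $d^*=\operatorname{td}(\beta^*)$ and $\rho^*=\operatorname{rk}(\beta^*)$. The starred numbers take account only of relations of bounded degree.

**Lemma 7.1.** $d^*-d\ge\rho^*-\rho$.

*Proof.* We use induction on $n$. If $d=0$, all four numbers vanish. Assume $d>0$.

Let $V_\lambda$ be the locus of $\beta_\lambda$ over $C_\lambda$, and let $V$ be the locus of $\beta^*$ over $C^*$. Choose a countable algebraically closed field $C_0\subset C^*$, containing $k$, over which $V$ is defined.

Enumerate the polynomials over $C_0$ that do not vanish at $\beta^*$, and represent each by a sequence of polynomials over the $C_\lambda$. Among the first $\lambda$ representatives, consider those that do not vanish identically on $V_\lambda$. Choose a smooth point $y_\lambda\in V_\lambda(C_\lambda)$ at which they are all nonzero. The class $y\in V(C^*)$ is then a generic point of $V$ over $C_0$.

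Parametrize $V_\lambda$ formally at $y_\lambda$ as $y_\lambda+\xi_\lambda$. Here $\xi_\lambda\in C_\lambda[[s_1,\dots,s_d]]^n$ has no constant term, and its linear part has rank $d$. Put $x_\lambda=\log\xi_\lambda$, coordinatewise. Taking classes of coefficients gives $\xi,x\in C^*[[s]]^n$ such that $\xi=\exp x$, the point $y+\xi$ lies on $V$, and the linear part of $x$ has rank $d$.

The module of $A$-linear relations among the $x_i$ is saturated in $A^n$. After acting on all the data by a fixed element of $\mathrm{GL}_n(A)$, we may assume that $x_1=\dots=x_b=0$ and that $x_{b+1},\dots,x_n$ are $k$-linearly independent. Since $d>0$, we have $b<n$. Let $d_1,\rho_1,d_1^*,\rho_1^*$ be the four numbers for the first $b$ coordinates of $\beta$.

The point $y+\xi$ lies in the fibre through $y$ of the projection of $V$ to the first $b$ coordinates. Since $y$ is generic over $C_0$, this fibre has dimension $d^*-d_1^*$. Hence
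$$\operatorname{trdeg}_{C^*}C^*(\xi)\le d^*-d_1^*.\tag{7.1}$$

The vectors $w\in A^n$ with $\sum\phi_{w_i}(\beta_{\lambda,i})\in C_\lambda$ form a module of rank $n-\rho$. Those supported on the first $b$ coordinates form a submodule of rank $b-\rho_1$. So the projection of this module to the last $n-b$ coordinates has rank $(n-b)-(\rho-\rho_1)$.

Each such $w$ satisfies $\sum\phi_{w_i}(\xi_{\lambda,i})=0$, and hence $\sum w_ix_{\lambda,i}=0$. Passing to the ultraproduct gives $(n-b)-(\rho-\rho_1)$ independent $C^*$-linear relations among $x_{b+1},\dots,x_n$. Thus
$$\operatorname{trdeg}_{C^*}C^*(x)\le\rho-\rho_1.\tag{7.2}$$

Apply Theorem B over $C^*$ to $x_{b+1},\dots,x_n$. With (7.1) and (7.2), it gives
$$(d^*-d_1^*)+(\rho-\rho_1)\ge(n-b)+d .$$
By induction, $d_1^*\ge d_1^*-d_1\ge\rho_1^*-\rho_1$. Adding these inequalities gives
$$d^*-d\ge(n-b)+\rho_1^*-\rho\ge\rho^*-\rho .\qquad∎$$

## 8. Proofs of Theorems C and A

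*Proof of Theorem C.* We use induction on $n$. Put $u_0=\tilde\pi$, $\alpha_i=\exp u_i$,
$$z=(\theta,u_0,\dots,u_n,\alpha_1,\dots,\alpha_n),$$
and $R=\Lambda[z]$. Suppose that
$$\operatorname{trdeg}_{k_\Lambda}\operatorname{Frac}R\le n.\tag{8.1}$$
By Proposition 5.1(a), some $\alpha_i$ is transcendental over $k_\Lambda$. Choose the ultrafilter by Lemma 2.3 for this $\alpha_i$, and use the notation of §4. By Lemma 2.2, $\bar\alpha_i\in K$ is transcendental over $k_\Lambda$.

Let $K_\lambda$ be an algebraic closure of $K$, and let $C_\lambda$ be the algebraic closure of $k_\Lambda$ in it. The maps $v\mapsto\bar v$ give an embedding of $R$ in $K^*$. Apply §7 to $\beta_\lambda=(\bar\alpha_1,\dots,\bar\alpha_n)$, so that $\beta^*=\alpha$. We have $\rho^*\ge1$.

Replace $(u_1,\dots,u_n)$ by its image under a suitable fixed element of $\mathrm{GL}_n(A)$. This does not change $R$. We may then assume that
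$$\alpha_1,\dots,\alpha_b\in C^*,\qquad b=n-\rho^*<n .$$
Let $1+g$ be the dimension of the $k$-span of $\bar u_0,\dots,\bar u_b$ in $K$, for almost all $\lambda$. We bound $\operatorname{trdeg}_{k_\Lambda}K$ in two incompatible ways.

*Lower bound.* Choose $I\subset\{1,\dots,b\}$ of size $g$ such that $\bar u_0$ and the $\bar u_i$, $i\in I$, are $k$-linearly independent. Choose $J\subset\{b+1,\dots,n\}$ of size $\rho$ such that the $\bar\alpha_j$, $j\in J$, are $A$-linearly independent modulo $C_\lambda$. Both sets can be taken fixed.

If $\operatorname{trdeg}_{k_\Lambda}K\le g+\rho$, then Proposition 4.1 applies to the $u_i$ with $i\in I\cup J$. Its conclusion (1), read modulo $C_\lambda$, gives $a_j=0$ for $j\in J$. Its conclusion (2) then gives $a_i=0$ for $i\in I$. This is impossible. Hence
$$\operatorname{trdeg}_{k_\Lambda}K\ge g+\rho+1.\tag{8.2}$$

*Upper bound.* Put $R_0=\Lambda[\theta,u_0,\dots,u_b,\alpha_1,\dots,\alpha_b]$. Since $b<n$, the induction hypothesis and (8.1) show that $R$ has transcendence degree at most $n-b-1=\rho^*-1$ over $R_0$.

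The linear relations among $\bar u_0,\dots,\bar u_b$ pass to $C^*$-linear relations in $K^*$. Also $\alpha_1,\dots,\alpha_b\in C^*$. Therefore $\operatorname{trdeg}_{C^*}C^*(R_0)\le1+g$, and so
$$\operatorname{trdeg}_{C^*}C^*(R)\le g+\rho^* .$$
Thus $C^*(R)$ has transcendence degree at most $g+\rho^*-d^*$ over $C^*(\alpha)$.

Choose a transcendence basis for this extension among $u_0,\dots,u_n$. Each remaining $u_i$ satisfies a polynomial equation, with nonzero leading coefficient, over the ring generated by $C^*$, $\alpha$ and this basis. These finitely many equations and inequations hold in $K_\lambda$ for almost all $\lambda$. Hence $K$ has transcendence degree at most $g+\rho^*-d^*$ over $k_\Lambda(\bar\alpha)$. By Lemma 7.1,
$$\operatorname{trdeg}_{k_\Lambda}K\le g+\rho^*-d^*+d\le g+\rho .$$
This contradicts (8.2). ∎

*Proof of Theorem A.* Since $\exp(au)=\phi_a(\exp u)$, the algebraic closure of $k(u,\exp u)$ depends only on the $k$-span of the $u_i$.

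First let $(\Lambda,F)$ be admissible and let $u'_1,\dots,u'_n\in F$ be $k$-linearly independent. Then
$$\operatorname{trdeg}_{k_\Lambda}k_\Lambda(u',\exp u')\ge n.\tag{8.3}$$
Indeed, if $\tilde\pi$ lies in their span, apply Theorem C to a basis containing $\tilde\pi$. Otherwise apply it to $\tilde\pi,u_1',\dots,u'_n$. Removing $\tilde\pi$ lowers the transcendence degree by at most one.

Now let $u_1,\dots,u_n\in\mathbb C_\infty$ be $k$-linearly independent. After dividing by a power of $\theta$, we may assume $|u_i|\le1$. Put $\Lambda_0=\overline{\mathbb F}_q$ and $F_0=\Lambda_0((1/\theta))(\tilde\pi)\subset\mathbb C_\infty$. Let $B$ be the image of $F_0\langle X\rangle$ in $\mathbb C_\infty$ under $X_i\mapsto u_i$.

Lemma 6.1 gives an admissible pair $(\Lambda,F)$ and elements $u_i'=\iota(u_i)\in F$, which are again $k$-linearly independent. Since $k_{\Lambda_0}$ is algebraic over $k$, that lemma and (8.3) give
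$$\operatorname{trdeg}_kk(u,\exp u)\ge\operatorname{trdeg}_{k_\Lambda}k_\Lambda(u',\exp u')\ge n .\qquad∎$$
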